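\documentclass[reqno,oneside,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.4cm,right=2.4cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

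\title{The relative Bogomolov conjecture beyond Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given an abelian scheme of relative dimension $g$ over $\Qb$, the relative Bogomolov conjecture predicts that points of small N\'eron--Tate height are not Zariski dense in a subvariety of dimension less than $g$, unless a subgroup accounts for them. We prove it when every non-isotrivial simple factor of dimension at least two has Picard number at least two, and in particular for all abelian schemes with real multiplication. We also reduce the whole conjecture to the case of Picard number one. Over a curve, we obtain S.~Zhang's conjecture on small values of a section for every family of Picard number at least two. This extends theorems of DeMarco--Mavraki and K\"uhne on products of elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

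\subsection{Main results}
Let $A\to S$ be an abelian scheme of relative dimension $g\geq 1$ over a smooth irreducible quasiprojective variety, all defined over $\Qb\subset\C$. A symmetric relatively ample line bundle gives a \emph{fibrewise N\'eron--Tate height} $\hh\colon A(\Qb)\to\R_{\geq0}$. By the Picard number, the endomorphisms and the simple factors of $A$ we mean those of its geometric generic fibre. A factor is \emph{isotrivial} if it can be defined over $\Qb$.

Let $X\subset A$ be an irreducible closed subvariety dominating $S$. It is \emph{weakly transverse} if no component of its geometric generic fibre lies in a proper algebraic subgroup. A non-torsion section of a simple abelian scheme is an example. It is \emph{small} if
\[
X(\varepsilon)=\{x\in X(\Qb)\mid \hh(x)\leq\varepsilon\}
\]
is Zariski dense in $X$ for every $\varepsilon>0$.

By the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}, torsion points are not Zariski dense in a weakly transverse $X$ with $\dim X<g$. The \emph{relative Bogomolov conjecture}, formulated by Dimitrov, Gao and Habegger \cite{DGH} after S.~Zhang \cite{ZhICM}, asserts that such an $X$ is not small. Call a simple factor \emph{exceptional} if it is non-isotrivial, has dimension at least two, and has Picard number one. We prove the conjecture in the absence of such factors.

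\begin{bigthm}\label{thmA}
Suppose that $A$ has no exceptional factor. If $X\subset A$ is weakly transverse and $\dim X<g$, then $X(\varepsilon)$ is not Zariski dense in $X$ for some $\varepsilon>0$.

This applies in particular when $A$ has real multiplication, that is, when $\End(A)\otimes\Q$ contains a product of totally real fields of total degree $g$.
\end{bigthm}

The bound on $\dim X$ cannot be relaxed. For instance, the point with abscissa $2$ on $y^2=x(x-1)(x-\lambda)$ is torsion for infinitely many $\lambda$.

Over a curve we can allow exceptional factors, provided that $A$ itself is not exceptional.

\begin{bigthm}\label{thmB}
Suppose that $S$ is a curve and that $A$ has Picard number at least two. If $P\colon S\to A$ is a weakly transverse section, then there is $\varepsilon>0$ such that
\[
\{s\in S(\Qb)\mid \hh(P(s))\leq\varepsilon\}
\]
is finite.
\end{bigthm}

Both statements follow from the next one, which makes no assumption on $A$.

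\begin{bigthm}\label{thmC}
Let $X\subset A$ be weakly transverse and small.
\begin{enumerate}
\item If $A_1,\dots,A_k$ are the exceptional factors of $A$, repeated according to their multiplicities, then
\[
\dim X\geq g-\sum_{j=1}^k(\dim A_j-1).
\]
\item If $\dim X<g$, then after a generically finite base change $A$ has an exceptional quotient $A'$ with the following property: the image of $X$ in the universal abelian variety, under the classifying map of $A'$, has dimension less than the relative dimension of $A'$.
\end{enumerate}
In particular, the relative Bogomolov conjecture is equivalent to its special case of Picard number one.
\end{bigthm}

\begin{rmk}
\begin{enumerate}
\item The Picard number is one exactly when $\End(A)\otimes\R$ is $\R$, $\C$ or the quaternion algebra $\HH$. Thus Theorem~\ref{thmB} covers every non-simple family, and every family of abelian surfaces with $\End(A)\neq\Z$.
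\item We do not prove the conjecture for exceptional $A$. This remaining case includes the non-isotrivial families with $g\geq2$ and $\End(A)=\Z$.
\end{enumerate}
\end{rmk}

\subsection{Background and strategy of the proofs}
When $S$ is a point, the conjecture is the theorem of Ullmo \cite{Ul} and S.~Zhang \cite{Zh98}. Before that theorem, Zhang \cite{Zh95} had treated curves whose Jacobian has Picard number at least two, so our hypothesis has a precedent in the absolute case. In his 1998 ICM address \cite[\S4]{ZhICM}, he conjectured the conclusion of Theorem~\ref{thmB} for non-torsion sections of non-isotrivial simple families with $g\geq2$. The analogue for torsion values was established by Masser and Zannier \cite{MZ15,MZ20}, and over bases of any dimension in \cite{GH}. Those proofs count rational points in Betti coordinates, and so do not apply to non-torsion points of small height.

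For small points, DeMarco and Mavraki \cite{DM20,DM24} settled the case of curves in fibred products of elliptic surfaces. K\"uhne \cite{KuRB} then proved the conjecture for all subvarieties of fibred products of elliptic curves. Theorem~\ref{thmA} contains his result. We know of no earlier proof of Zhang's conjecture for a non-isotrivial simple family. The recent Bogomolov theorems over globally valued fields (see \cite{Hu,LLY}) describe subvarieties of height zero up to translation by a point of height zero. They leave open whether that point is torsion, which for a section is the whole question.

We take our plan from the work of Abboud and Y.~Zhang \cite{AZ} on families of regular plane automorphisms. They first prove a non-degeneracy statement. They then apply the equidistribution theorem of Yuan and Zhang \cite{YZ} to a single sequence of small points and two adelic line bundles, built from the expanded and contracted divisors $\theta^+$ and $\theta^-$. The two limit measures are proportional, and a rigidity theorem rules this out. Now, on an abelian surface with multiplication by a real quadratic field, a unit of infinite order is an automorphism of positive entropy. Its classes $\theta^\pm$ correspond to two complementary idempotents of $\End(A)\otimes\R$. For a general $A$ we use all symmetric idempotents in their place. Picard number one is the case where only $0$ and $1$ are available.

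The comparison of limit measures also underlies \cite{DM20,DM24,KuRB}, and K\"uhne already combines it with monodromy and the mixed Ax--Schanuel theorem. The use of monodromy to turn Betti coordinates into free complex parameters goes back to Andr\'e, Corvaja and Zannier \cite{ACZ}. Our non-degeneracy statement, Proposition~\ref{prop:rank}, extends Gao's lower bound for the rank of the Betti map \cite{GaoB} to complex endomorphisms, and is proved by his method.

The new step is the rigidity. We view the tangent spaces of $X$ as subspaces of the Lie algebra of one fibre. Equidistribution forces a certain determinant to be the same for all of them. We show that this persists under the complex monodromy group, and hence for limits in the Grassmannian (Proposition~\ref{prop:constant}). A limit under a maximal torus is spanned by weight vectors. Because the monodromy representation is minuscule, such a subspace is too special to satisfy the rank inequality.

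\section{Marked families and Betti forms}\label{sec:marked}

\subsection{Marked families}
A \emph{marked family} $(A,P)$ over $X$ is an abelian scheme $A$ over a smooth irreducible quasiprojective $\Qb$-variety $X$, together with a section $P$. It is weakly transverse, or small, if $P(X)$ is. A subvariety as in \S\ref{sec:intro} gives a marked family over its smooth locus, by base change and the diagonal section. From now on the dimension of an abelian scheme means its relative dimension.

The \emph{variation} $d(A,P)$ is the least transcendence degree of an algebraically closed field of definition of the geometric generic fibre of $(A,P)$. Equivalently, it is the dimension of the image of $P(X)$ in the universal abelian variety, for any choice of polarisation and level structure. Thus $d(A,P)\leq\dim X$. For an abelian subscheme $B$, let $P_B$ be the image of $P$ in $A/B$, and put
\[
d=d(A,P),\qquad d_B=d(A/B,P_B).
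\]

A homomorphism of abelian schemes increases N\'eron--Tate heights by at most a constant factor. It follows that smallness does not depend on the line bundle. Smallness, weak transversality and variation are unchanged by isogenies and by dominant base change, and the first two pass to quotients.

\begin{lemma}\label{lem:basic}
Let $(A,P)$ be weakly transverse and small. If $A$ is isotrivial, then $d=\dim A$. In all cases, $d_B\geq1$ for every $B\neq A$.
\end{lemma}

\begin{proof}
In the isotrivial case we may assume $A=A_0\times X$. The closure of the image of $P$ in $A_0$ has dimension $d$. By \cite{Zh98} it is a torsion translate of an abelian subvariety, so it equals $A_0$ by weak transversality. If $d_B=0$, then $A/B$ is isotrivial, and the first assertion gives $A/B=0$.
\end{proof}

\subsection{Over the complex numbers}\label{subsec:complex}
Let $\tX$ be the universal cover of $X(\C)$, and fix $x_0\in\tX$. Put $V=H_1(A_{x_0},\Q)$, and let $Q$ be the Riemann form of a polarisation. For $x\in\tX$ we have $\Lie A_x=V_\C/F_x$, where the subspace $F_x$ depends holomorphically on $x$ and $V_\C=F_x\oplus\overline{F_x}$. We set
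\[
F=F_{x_0},\qquad \fa=\overline F\simeq\Lie A_{x_0}.
\]
For the appropriate sign, $\langle u,v\rangle=\pm iQ(u,\overline v)$ is a positive definite hermitian form on $\fa$.

A holomorphic logarithm of $P$ is a holomorphic family of affine subspaces $\Lambda_x\subset V_\C$ with direction $F_x$. The \emph{Betti map} $\beta\colon\tX\to V_\R$ is given by
\[
\{\beta(x)\}=\Lambda_x\cap\overline{\Lambda_x}.
\]
For each deck transformation $\sigma$ we have $\Lambda_{\sigma x}=\gamma_\sigma\Lambda_x$, where $\sigma\mapsto\gamma_\sigma$ is the monodromy representation by integral affine maps. Let $\Gamma\subset V\rtimes\Sp(V,Q)$ be its image. Let $G$ be the Zariski closure of $\Gamma$, and let $H\subset\Sp(V,Q)$ be the group of linear parts of $G$.

We call $(A,P)$ \emph{normalised} if $\dim X=d$, the polarisation is principal, all endomorphisms are defined over $X$, and $G$ is connected. One reduces to this case as follows: apply an isogeny and add a level structure after a base change, replace $X$ by a smooth open subset of its image in the universal abelian variety, and take a finite \'etale cover. We assume that $(A,P)$ is normalised until the end of \S\ref{sec:rank}.

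Let $J\subset\End(A)\otimes\Q$ be the subspace fixed by the Rosati involution $\dagger$. It is identified with the rational N\'eron--Severi group, so $\dim J$ is the Picard number. Elements of $J_\R$ act on $\fa$ as self-adjoint operators, and the ample classes are the positive definite ones. A \emph{projector} is an idempotent of $J_\R$. The \emph{Betti form} of $t\in J_\R$ is
\[
\omega_t(u,v)=Q\bigl(t\,\mathrm d\beta(u),\mathrm d\beta(v)\bigr).
\]
It descends to a real analytic $(1,1)$-form on $X(\C)$. For ample $t$ it is semipositive, and it is bounded above and below by positive multiples of $\omega_1$. In local coordinates $x_1,\dots,x_d$, the density of $\omega_t^d$ is a universal non-zero constant times
\begin{equation}\label{eq:density}
\det\Bigl(Q\bigl(t\,\partial_{x_i}\beta,\ \partial_{\overline{x}_j}\beta\bigr)\Bigr)_{1\leq i,j\leq d}.
\end{equation}

\subsection{Over a number field}
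Let $K\subset\C$ be a number field over which $(A,P)$, the polarisation and all endomorphisms are defined. An ample $t\in J$ is the class of a symmetric rigidified $\Q$-line bundle over $K$, whose N\'eron--Tate height we denote by $\hh_t$. This bundle has a nef invariant adelic extension \cite[Chapter~6]{YZ}. The curvature of its pull-back by $P$ is $\omega_t$, up to a normalising constant.

A sequence in $X(\Qb)$ is \emph{generic} if each proper closed subset contains only finitely many of its terms.

\begin{thm}[\cite{KuEq,YZ}]\label{thm:equi}
Let $t\in J$ be ample, and suppose that $\omega_t^d$ is not identically zero. Then $\omega_t^d$ has finite mass. If $(x_n)$ is generic and $\hh_t(P(x_n))\to0$, then the uniform probability measures on the Galois orbits of the $x_n$ over $K$ converge weakly to $\omega_t^d/\int_{X(\C)}\omega_t^d$.
\end{thm}

\section{Monodromy}\label{sec:monodromy}

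\subsection{The linear part}
Let $\fh$ be the Lie algebra of $H$, let $E=\End_H(V)$, and let $I$ be the complex structure on $V_\R$ at $x_0$. We use the following classical facts. The first two come from the theorem of the fixed part and the normality of $H$ in the generic Mumford--Tate group \cite[\S4]{De71}, \cite{An}. The third says that the simple factors of that group act through minuscule representations \cite[\S1.3]{De79}, \cite[\S3]{Se}.

\begin{thm}\label{thm:hodge}
\begin{enumerate}
\item The group $H$ is semisimple, and it is trivial if and only if $A$ is isotrivial. Moreover $[I,\fh_\R]\subset\fh_\R$, and every $F_x$ lies in the orbit $H(\C)F$.
\item An element of $E$ which preserves $F_x$ for one $x$ belongs to $\End(A)\otimes\Q$.
\item The weights of each irreducible constituent of the $H$-module $V_\C$ form a single orbit of the Weyl group.
\end{enumerate}
\end{thm}

By (3), the weights of a constituent have multiplicity one, and non-isomorphic constituents have no weight in common.

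Every derivation of $\fh_\R$ is inner. Hence $I=I_H+I'$ with $I_H\in\fh_\R$ and $I'\in E_\R$. These two elements commute and are semisimple. Let $M$ be the centraliser of $I_H$ in $H$, which is also the centraliser of $I$ in $H$. It is connected, it has the same rank as $H$, and $M(\C)$ preserves both $F$ and $\fa$. The group $M(\R)$ is compact and acts unitarily on $\fa$. We fix a maximal torus $T$ of $M$ defined over $\R$. Its weight spaces in $\fa$ are mutually orthogonal and stable under $\End(A)$.

\begin{lemma}\label{lem:dichotomy}
Suppose that $A$ is not isotrivial. Then one of the following holds.
\begin{enumerate}
\item There is a projector $e\neq0,1$ such that $e\fa$ and $(1-e)\fa$ have no $T$-weight in common.
\item $\End(A)\otimes\R=E_\R\simeq\mathrm{Mat}_n(\DD)$ with $\DD\in\{\R,\C,\HH\}$, and $\dagger$ is the conjugate transpose. Every weight space of $T$ in $\fa$ is a simple $E_\C$-module.
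\end{enumerate}
\end{lemma}

\begin{proof}
The centre of $E$ commutes with $I_H$ and $I'$, so it lies in $\End(A)\otimes\Q$. The involution $\dagger$ permutes the primitive central idempotents of $E_\R$. Since it is positive, it fixes each of them. If there are at least two, let $e$ be one of them. Then $eV_\C$ and $(1-e)V_\C$ have no common constituent, and (1) follows.

Otherwise $E_\R$ is simple. Write $V_\C=\bigoplus_\lambda V_\lambda\otimes L_\lambda$, where the $V_\lambda$ are the distinct constituents and the $L_\lambda$ are simple $E_\C$-modules. There is either one $V_\lambda$ or a pair of complex conjugate ones. We have $I_H\neq0$, since otherwise $H(\R)$ would be compact and the integral linear monodromy would be finite. As $I_H$ is real, it acts non-trivially on each $V_\lambda$. It is semisimple and traceless, so it has at least two eigenvalues there. But $I=I_H+I'$ has only two eigenvalues, so $I'$ is scalar on each $L_\lambda$. Therefore $E$ commutes with $I$, and $E=\End(A)\otimes\Q$.

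A positive involution of $\mathrm{Mat}_n(\DD)$ is the conjugate transpose in a suitable basis. Finally, each weight space of $V_\C$ is isomorphic to some $L_\lambda$, by Theorem~\ref{thm:hodge}(3).
\end{proof}

\subsection{The translation part}
Let $Y\subset X_\C$ be an irreducible closed subvariety, and choose a component $\widetilde Y\subset\tX$ of the preimage of its smooth locus. Let $G_Y\subset G$ be the identity component of the Zariski closure of the corresponding monodromy group. We recall two results. The first combines Andr\'e's normality theorem with Manin's theorem of the kernel.

\begin{thm}[\cite{An,Ma}]\label{thm:andre}
The group $G_Y/(G_Y\cap V)$ is semisimple, and $G_Y\cap V$ is a rational sub-Hodge structure of $V$ at each point of $\widetilde Y$. If $\Gamma$ has a fixed point in $V$, then a non-zero multiple of $P$ is a constant section of the constant part of $A$.
\end{thm}

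The second is a consequence of the mixed Ax--Schanuel theorem. It is due to Gao for universal abelian varieties; see \cite{GK} for general variations of mixed Hodge structure.

\begin{thm}[\cite{GaoA,GK}]\label{thm:AS}
The subspaces $\Lambda_x$, for $x\in\widetilde Y$, lie in a single $G_Y(\C)$-orbit $\mathcal D_Y$. Let $Z\subset\widetilde Y$ be a connected locally closed complex submanifold whose image is Zariski dense in $Y$. If a closed algebraic subset $\Sigma\subset\mathcal D_Y$ contains $\Lambda_x$ for all $x\in Z$, then
\[
\dim Y-\dim Z\geq\operatorname{codim}_{\mathcal D_Y}\Sigma .
\]
\end{thm}

Suppose that an $H$-stable rational subspace of $V$ is a sub-Hodge structure at one point. The orthogonal projection onto it then lies in $\End(A)\otimes\Q$, by Theorem~\ref{thm:hodge}(2). So the subspace is the homology $V_B$ of an abelian subscheme $B$.

\begin{lemma}\label{lem:full}
If $(A,P)$ is weakly transverse and small, then $G=V\rtimes H$.
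\end{lemma}

\begin{proof}
By the preceding remark, $G\cap V=V_B$ for some $B$. The semisimple group $G/V_B$ acts on $V/V_B$ by affine maps, so it has a fixed point. By Theorem~\ref{thm:andre}, a multiple of $P_B$ is a constant section of the constant part of $A/B$. This constant part is all of $A/B$, by weak transversality. Hence $d_B=0$, and $B=A$ by Lemma~\ref{lem:basic}.
\end{proof}

\emph{We assume $G=V\rtimes H$ until the end of \S\ref{sec:rank}.}

\begin{lemma}\label{lem:general}
There is a countable union $X_0$ of proper closed subvarieties of $X_\C$ with the following property. For every irreducible closed subvariety $Y\not\subset X_0$, there is an abelian subscheme $B$ such that $G_Y\cap V=V_B$ and $\dim Y\leq d-d_B$.
\end{lemma}

\begin{proof}
We use Chow varieties and generic topological triviality \cite{Ve}. They show that the smooth loci of the irreducible subvarieties of $X_\C$ are the fibres of countably many smooth algebraic families $\mathcal Y\to R$, each of which is a topological fibration over a smooth connected base. Put in $X_0$ the closure of the image of each $\mathcal Y$ which does not dominate $X$. For each of the countably many $B$, also put in $X_0$ the locus where the classifying map of $(A/B,P_B)$ has local fibre dimension greater than $d-d_B$.

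Let $Y\not\subset X_0$. Its smooth locus is a fibre of a dominant family $\mathcal Y$. The image of $\pi_1(\mathcal Y)$ has finite index in $\pi_1(X(\C))$, and it normalises the image of the fundamental group of the fibre. As $G$ is connected, $G_Y$ is normal in $G$. So $G_Y\cap V$ is $H$-stable, and it equals $V_B$ for some $B$.

Commutators of $G_Y$ with translations lie in $V_B$. Hence $G_Y$ acts on $V/V_B$ by translations. Since $G_Y/V_B$ is semisimple, this action is trivial. On a finite cover of the smooth locus of $Y$, the family $A/B$ is therefore constant, and $P_B$ is a morphism to an abelian variety which is zero on $H_1$. Such a morphism is constant. Thus the classifying map of $(A/B,P_B)$ contracts $Y$, and $\dim Y\leq d-d_B$.
\end{proof}

\subsection{Continuation of identities between Betti forms}
We now transport all tangent spaces of $\tX$ to $\fa$. Set
\[
\Omega=\{(x,\gamma)\in\tX\times G(\C)\mid\gamma\Lambda_x=F\}.
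\]
By Theorem~\ref{thm:hodge}(1), this is a principal bundle over $\tX$ under the stabiliser of $F$ in $G(\C)$. That stabiliser is the semidirect product of $F$ with a parabolic subgroup of $H(\C)$. So $\Omega$ is a connected complex manifold.

For $y=(x,\gamma)\in\Omega$, let
\[
C_y\colon T_x\tX\longrightarrow\fa
\]
be the differential at $x$ of the holomorphic map $x'\mapsto\gamma\Lambda_{x'}\cap\fa$. It depends holomorphically on $y$. The group $M(\C)$ acts on $\Omega$ by $h(x,\gamma)=(x,h\gamma)$, and
\begin{equation}\label{eq:equivariance}
C_{hy}=h\circ C_y .
\end{equation}

\begin{prop}\label{prop:continuation}
Suppose that $\sum_k c_k\,\omega_{t_k}^d=0$ on $X(\C)$, for finitely many $c_k\in\R$ and $t_k\in J_\R$. Then, for every $y=(x,\gamma)\in\Omega$ and every basis $(\xi_i)$ of $T_x\tX$,
\[
\sum_k c_k\det\bigl(\langle t_kC_y\xi_i,C_y\xi_j\rangle\bigr)_{i,j}=0 .
\]
\end{prop}

\begin{proof}
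For $x,x'\in\tX$ and $\gamma,\gamma'\in G(\C)$, let $b(x,x';\gamma,\gamma')$ be the intersection point of $\gamma\Lambda_x$ and $\gamma'\overline{\Lambda_{x'}}$, whenever these affine spaces are transverse. It is holomorphic in $x$, antiholomorphic in $x'$ and rational in $(\gamma,\gamma')$. The expression
\[
\Phi=\sum_kc_k\det\Bigl(Q\bigl(t_k\,\partial_{x_i}b,\ \partial_{\overline{x}'_j}b\bigr)\Bigr)\;
\mathrm dx_1\wedge\dots\wedge\mathrm dx_d\otimes\mathrm d\overline x'_1\wedge\dots\wedge\mathrm d\overline x'_d
\]
does not depend on the local coordinates.

First take $\gamma=\gamma'=1$. Then $b(x,x)=\beta(x)$, so $\Phi$ vanishes on the diagonal by \eqref{eq:density}. The diagonal is a totally real submanifold of maximal dimension in the product of $\tX$ with its conjugate. The domain of $\Phi$ is the complement of a proper analytic subset of this product, so it is connected. Hence $\Phi$ vanishes on all of it.

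Since $\Lambda_{\sigma x}=\gamma_\sigma\Lambda_x$ and $\gamma_\sigma$ is real, it follows that $\Phi=0$ whenever $(\gamma,\gamma')\in\Gamma\times\Gamma$. For fixed $(x,x')$, the function $\Phi$ is regular on a Zariski open subset of $G\times G$, and $\Gamma\times\Gamma$ is Zariski dense in $G\times G$. Thus $\Phi$ vanishes wherever it is defined.

Finally, let $y=(x,\gamma)\in\Omega$, and evaluate at $x'=x$ and $\gamma'=\overline\gamma$. The two affine spaces are $F$ and $\overline F$. At this point $\partial_{x_i}b=C_y(\partial_{x_i})$ and $\partial_{\overline x'_j}b=\overline{C_y(\partial_{x_j})}$, which gives the formula.
\end{proof}

\section{Non-degeneracy and a rank inequality}\label{sec:rank}

For $a\in\End(A)\otimes\C$, define
\[
r(a)=\max_{y\in\Omega}\ \rank(a\circ C_y).
\]
The maximum is attained outside a proper analytic subset of $\Omega$. For an abelian subscheme $B$, write $\fa_B=\fa\cap V_{B,\C}$. Its dimension is $\dim B$.

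\begin{prop}\label{prop:rank}
For every $a\in\End(A)\otimes\C$ there is an abelian subscheme $B\subset A$ such that
\[
r(a)\geq d_B+\dim a\fa_B .
\]
\end{prop}

\begin{proof}
As $a$ commutes with $H$, the dimension of $aF_x$ is constant. So
\[
\mathcal E=\{(x,v)\in\tX\times aV_\C\mid v\in a\Lambda_x\}
\]
is a holomorphic affine bundle over $\tX$. Let $q\colon\mathcal E\to aV_\C$ be the second projection.

We compute the kernel of $\mathrm dq$ at a point $(x,av_0)$, where $v_0\in\Lambda_x$. Choose $y=(x,\gamma)\in\Omega$ with $\gamma v_0=0$. Then $s(x')=\gamma^{-1}(\gamma\Lambda_{x'}\cap\fa)$ is a local holomorphic section of $(\Lambda_{x'})$ through $v_0$. The kernel of $\mathrm dq$ projects isomorphically onto
\[
\{\xi\in T_x\tX\mid a\,\mathrm ds(\xi)\in aF_x\}.
\]
Apply the linear part of $\gamma$. The condition becomes $aC_y\xi\in aF$, which means $aC_y\xi=0$.

Hence $\ker\mathrm dq$ has dimension $d-r(a)$ on a non-empty open subset of $\mathcal E$. Choose $(x,v)$ in this subset with $x$ not above $X_0$. By the constant rank theorem, there is a connected locally closed submanifold $Z\subset\tX$ through $x$, of dimension $d-r(a)$, such that $v\in a\Lambda_{x'}$ for all $x'\in Z$.

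Let $Y$ be the Zariski closure of the image of $Z$. It is irreducible and not contained in $X_0$. Replace $Z$ by a connected open subset lying above the smooth locus of $Y$, and choose $\widetilde Y\supset Z$. Let $B$ be given by Lemma~\ref{lem:general}, and put
\[
\Sigma=\{\Lambda\in\mathcal D_Y\mid v\in a\Lambda\}.
\]
The group $V_{B,\C}$ acts on $\mathcal D_Y$ by translations. Fix $\Lambda\in\mathcal D_Y$, with direction $F'\in H(\C)F$. The set of $u\in V_{B,\C}$ with $\Lambda+u\in\Sigma$ is either empty or a fibre of the linear map $V_{B,\C}\to aV_\C/aF'$ induced by $a$. Since $H$ preserves $V_B$ and commutes with $a$, this map has rank $\dim a\fa_B$. So the preimage of $\Sigma$ under the action map $V_{B,\C}\times\mathcal D_Y\to\mathcal D_Y$ has codimension at least $\dim a\fa_B$. The action map is smooth and surjective, so the same bound holds for $\Sigma$. Theorem~\ref{thm:AS} now gives
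\[
d-d_B\geq\dim Y\geq d-r(a)+\dim a\fa_B. \qedhere
\]
\end{proof}

Suppose that $r(1)=d$. For $y$ such that $C_y$ is injective, let $W_y\subset\fa$ be its image. Let $\cW$ be the closure of the set of all $W_y$ in the Grassmannian of $d$-planes of $\fa$, for the analytic topology. By \eqref{eq:equivariance}, $\cW$ is stable under $M(\C)$.

To a subspace $W\subset\fa$ with orthonormal basis $(w_i)$, we attach the polynomial
\[
c_W(t)=\det\bigl(\langle tw_i,w_j\rangle\bigr)_{i,j},\qquad t\in J_\R .
\]
It depends continuously on $W$, and $c_W(1)=1$.

\begin{prop}\label{prop:constant}
Suppose that $(A,P)$ is small and that $r(1)=d$. Then the polynomial $c_W$ is the same for all $W\in\cW$. Moreover, for every projector $e$,
\begin{equation}\label{eq:allranks}
\dim eW=r(e)\qquad\text{for all }W\in\cW .
\end{equation}
\end{prop}

\begin{proof}
If $\omega_1^d$ were identically zero, Proposition~\ref{prop:continuation} would show that no $C_y$ is injective. So $\omega_t^d\not\equiv0$ for every ample $t\in J$.

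There are only countably many proper closed subsets of $X$ defined over $\Qb$. Smallness therefore gives a generic sequence $(x_n)$ with $\hh(P(x_n))\to0$. Then $\hh_t(P(x_n))\to0$ for every ample $t\in J$. Applying Theorem~\ref{thm:equi} to $t$ and to $1$, we obtain a constant $c(t)$ such that
\[
\omega_t^d=c(t)\,\omega_1^d .
\]
Evaluation at a point where $\omega_1^d\neq0$ shows that $c$ is a polynomial. The ample rational classes are Zariski dense in $J_\R$, so the identity holds for all $t\in J_\R$. By Proposition~\ref{prop:continuation}, $c_{W_y}=c$ whenever $C_y$ is injective. By continuity, $c_W=c$ for all $W\in\cW$.

For a projector $e$, the matrix $(\langle ew_i,w_j\rangle)=(\langle ew_i,ew_j\rangle)$ is positive semidefinite of rank $\dim eW$. So $\dim eW$ is the degree of the polynomial $s\mapsto c(1+se)$, which does not depend on $W$. Taking $W=W_y$ with $y$ general gives \eqref{eq:allranks}.
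\end{proof}

\section{Proof of Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC}}

We prove one statement which yields both parts of Theorem~\ref{thmC}. A \emph{size function} $w$ for $A$ assigns an integer $w(A_0)$ to each isogeny class of simple factors $A_0$. We require $w(A_0)\in\{1,\dim A_0\}$ if $A_0$ is exceptional, and $w(A_0)=\dim A_0$ otherwise. We extend $w$ additively to $A$ and its quotients.

\begin{thm}\label{thm:main}
Let $(A,P)$ be a normalised marked family which is weakly transverse and small, and let $w$ be a size function. If $d<w(A)$, then there is an abelian subscheme $B$ such that $A/B$ is exceptional and $d_B<w(A/B)$.
\end{thm}

\begin{proof}
Replace $A$ by a quotient of least dimension satisfying $d_B<w(A/B)$, and normalise again. Then $A\neq0$. By Lemma~\ref{lem:basic} and minimality,
\begin{equation}\label{eq:minimal}
1\leq d<w(A)\leq g,\qquad d_B\geq w(A/B)\quad\text{for all }B\neq0,
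\end{equation}
where $g=\dim A$. In particular $g\geq2$, and $A$ is not isotrivial by Lemma~\ref{lem:basic}. It remains to show that $A$ has Picard number one, which also implies that it is simple. By Lemma~\ref{lem:full} we have $G=V\rtimes H$, so \S\ref{sec:rank} applies.

Let $A^{(j)}$ be the isotypic components of $A$, and put $\kappa_j=w(A^{(j)})/\dim A^{(j)}\in(0,1]$. For $a\in\End(A)\otimes\C$, set
\[
w(a)=\sum_j\kappa_j\dim a\fa_{A^{(j)}} .
\]
Every abelian subscheme $B$ is the sum of its isotypic components $B^{(j)}\subset A^{(j)}$, and
\[
\dim a\fa_{A^{(j)}}\leq\dim a\fa_{B^{(j)}}+\dim A^{(j)}/B^{(j)} .
\]
Multiplying by $\kappa_j$ and summing, we get $w(a)\leq\dim a\fa_B+w(A/B)$. Now take $B$ as in Proposition~\ref{prop:rank}. If $B=0$, then $r(a)\geq d$. If $B\neq0$, then $r(a)\geq w(a)$ by \eqref{eq:minimal}. Thus
\begin{equation}\label{eq:position}
r(a)\geq\min\{d,w(a)\}\qquad\text{for all }a\in\End(A)\otimes\C .
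\end{equation}
In particular $r(1)=d$, and Proposition~\ref{prop:constant} applies.

Choose a cocharacter $\nu$ of $T_\C$ which separates the weights of $T$ in $\fa$. For $W\in\cW$, put
\[
W^\infty=\lim_{s\to\infty}\nu(s)W .
\]
This subspace belongs to $\cW$, and it is spanned by weight vectors. We follow the alternative of Lemma~\ref{lem:dichotomy}.

\medskip
\textbf{Case (i): there is a projector $e\neq0,1$ such that $e\fa$ and $(1-e)\fa$ have no common weight.} Take any $W\in\cW$. Each weight vector lies in $e\fa$ or in $(1-e)\fa$, so $W^\infty=eW^\infty\oplus(1-e)W^\infty$. By \eqref{eq:allranks} and \eqref{eq:position},
\[
d=r(e)+r(1-e)\geq\min\{d,w(e)\}+\min\{d,w(1-e)\}.
\]
The numbers $d$, $w(e)$ and $w(1-e)$ are positive, and $w(e)+w(1-e)=w(A)>d$. So the right-hand side exceeds $d$, and this case does not occur.

\medskip
\textbf{Case (ii): $\End(A)\otimes\R=E_\R=\mathrm{Mat}_n(\DD)$.} We must show that $n=1$. Here $A$ is isotypic, and $w(a)=\kappa\dim a\fa$ with $\kappa=w(A)/g$. Call a projector \emph{primitive} if it has rank one over $\DD$. For such a projector, $\dim e\fa=g/n$. We claim that some $W_0\in\cW$ has the following two properties.
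\begin{enumerate}
\item[(P1)] $W_0\cap e\fa\neq0$ for some primitive projector $e$.
\item[(P2)] If $\kappa=1$, then $e'W_0\neq e'\fa$ for some primitive projector $e'$.
\end{enumerate}

Let us first conclude from the claim. By (P1) and \eqref{eq:allranks}, we have $r(1-e)<d$. So \eqref{eq:position} gives
\begin{equation}\label{eq:lower}
\Bigl(1-\frac1n\Bigr)w(A)=w(1-e)<d .
\end{equation}
Suppose that $\kappa<1$. Then $A$ is isogenous to a power of an exceptional $A_0$ with $w(A_0)=1$. As $\End(A_0)\otimes\R$ is a division algebra, the exponent is $n$, and $w(A)=n$. Now \eqref{eq:minimal} and \eqref{eq:lower} give $n-1<d<n$, which is impossible. So $\kappa=1$. By (P2) and \eqref{eq:allranks}, we have $r(e')<g/n=w(e')$, and \eqref{eq:position} gives $d<g/n$. Together with \eqref{eq:lower}, this yields $g-g/n<g/n$. Hence $n=1$.

We now prove the claim.

\medskip
\textbf{Case (ii.a): $\DD=\C$ or $\HH$.} Take $W_0=W^\infty$ for any $W\in\cW$. For these two algebras, a simple $E_\C$-module is isomorphic to $\DD^n$ as an $E_\R$-module. A non-zero vector $v\in\DD^n$ is fixed by the orthogonal projection onto $v\DD$, which is a primitive projector. So every weight vector in $\fa$ is fixed by a primitive projector.

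Since $d\geq1$, the space $W_0$ contains a non-zero weight vector, and this gives (P1). Since $d<g$ and the weight spaces are orthogonal, there is also a non-zero weight vector $v'$ orthogonal to $W_0$. Let $e'$ be a primitive projector fixing it. Then $v'\in e'\fa$ is orthogonal to $e'W_0$, and this gives (P2).

\medskip
\textbf{Case (ii.b): $\DD=\R$.} A vector of $\C^n$ need not be proportional to a real vector, so a further argument is needed. Write $V_\R=V_0\otimes\R^n$, where $V_0$ is an absolutely irreducible $H$-module. Correspondingly $\fa=U\otimes\C^n$, with the product hermitian form. Here $m=\dim U=g/n$, the group $M(\C)$ acts on $U$, and $J_\R$ is the space of real symmetric matrices acting on $\C^n$.

The $M(\C)$-module $U$ is irreducible. To see this, write $\fh_\C=\fh^-\oplus\Lie M_\C\oplus\fh^+$ for the eigenspace decomposition under $\operatorname{ad}I$, where $\fh^+$ maps $U$ to $\overline U$. If $U'\subset U$ is $M(\C)$-stable, then $U'\oplus\fh^+U'$ is an $\fh_\C$-submodule of $V_{0,\C}$. So $U'=0$ or $U'=U$.

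The weights of $T$ in $U$ have multiplicity one. Let $u_1,\dots,u_m$ be an orthonormal basis of weight vectors, in increasing order of $\nu$-weight. Then
\[
W_y^\infty=\bigoplus_{k=1}^m u_k\otimes N_k(y),
\]
where $N_k(y)\subset\C^n$ consists of the coefficients of $u_k$ in the elements of $W_y\cap\bigl(\operatorname{span}(u_1,\dots,u_k)\otimes\C^n\bigr)$. Let $\Omega^\circ\subset\Omega$ be the complement of a proper analytic subset, chosen so that $C_y$ is injective and all these intersections have constant dimension on $\Omega^\circ$. It is connected, open and dense, and the $N_k(y)$ vary holomorphically on it.

\smallskip
\emph{The subspaces $N_k(y)$ do not depend on $y\in\Omega^\circ$.} For $N\subset\C^n$, define $c_N$ by the same formula as $c_W$. Let $c$ be the common polynomial of Proposition~\ref{prop:constant}. Then
\[
c=c_{W_y^\infty}=\prod_{k=1}^m c_{N_k(y)} .
\]
The polynomial $c$ has only finitely many divisors taking the value $1$ at $t=1$. So each $c_{N_k(y)}$ is independent of $y$. By continuity, it now suffices to show that $c_N$ determines $N$ up to complex conjugation.

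Extend $c_N$ to complex symmetric matrices $t$. It vanishes at $t$ exactly when the bilinear form $t$ is degenerate on $N\times\overline N$. Let $v\in\C^n$ be non-zero. If $v\in N\cup\overline N$, then $c_N(t)=0$ for every symmetric $t$ with $tv=0$.

Suppose instead that $v\notin N\cup\overline N$. Then $N$ and $\overline N$ embed in $\C^n/\C v$. Choose a basis $(p_i)$ of the intersection of their images, and complete it to bases $(p_i,q_j)$ and $(p_i,q'_j)$ of the two images. The vectors $p_i,q_j,q'_j$ are linearly independent. So there is a symmetric form on $\C^n/\C v$ with $t(p_i,p_i)=t(q_j,q'_j)=1$, and with all other pairings between these vectors equal to zero. Its pull-back to $\C^n$ satisfies $tv=0$ and $c_N(t)\neq0$. Thus $c_N$ determines the set $N\cup\overline N$, as required. We now write $N_k$ for $N_k(y)$.

\smallskip
\emph{The two extreme subspaces.} For $y\in\Omega^\circ$, we have $u_1\otimes N_1\subset W_y$, and the coefficient of $u_m$ in any element of $W_y$ lies in $N_m$. The same holds for $W_{hy}=hW_y$ when $h\in M(\C)$ is close to the identity. Since $U$ and its dual are irreducible and $M$ is connected, we deduce that
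\begin{equation}\label{eq:sandwich}
U\otimes N_1\subset W_y\subset U\otimes N_m\qquad\text{for all }y\in\Omega^\circ .
\end{equation}

Take $a\in\mathrm{Mat}_n(\C)=\End(A)\otimes\C$ with kernel $N_m$. By \eqref{eq:sandwich} we have $r(a)=0$, so $a=0$ by \eqref{eq:position}. Hence $N_m=\C^n$. The subspace $W_0=\bigoplus_k u_k\otimes N_k\in\cW$ therefore contains $u_m\otimes\C^n$, and (P1) holds for every primitive projector.

Finally, suppose that $\kappa=1$, and take $a$ with kernel $N_1$. By \eqref{eq:sandwich} and \eqref{eq:position},
\[
d-m\dim N_1=r(a)\geq\min\{d,\ g-m\dim N_1\}.
\]
As $d<g$, this forces $N_1=0$. So for every primitive projector $e'$, the space $e'W_0$ is orthogonal to $u_1\otimes e'\C^n$. This gives (P2), and completes the proof of the claim and of the theorem.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{thmC}]
Pass to the marked family defined by $X$, and normalise it. It is weakly transverse and small, and its variation $d$ is at most the dimension of the original $X$.

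For (1), take $w=1$ on all exceptional factors, so that $w(A)=g-\sum_j(\dim A_j-1)$. If $d<w(A)$, then Theorem~\ref{thm:main} gives a non-zero quotient with $d_B<1$. This contradicts Lemma~\ref{lem:basic}.

For (2), take $w=\dim$. Theorem~\ref{thm:main} gives an exceptional quotient $A'=A/B$ with $d_B<\dim A'$, which is the assertion. Restrict the universal abelian variety to a smooth dense open subset of the image of the base under the moduli map of $A'$. In this family, the closure of the image of $X$ is weakly transverse, small and of dimension $d_B$. So any counterexample to the conjecture produces one of Picard number one.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{thmA}]
The first assertion is Theorem~\ref{thmC}(1) with $k=0$. Suppose that $A$ has real multiplication. Then $\End(A)\otimes\R$ contains $g$ non-zero orthogonal idempotents. Their images in $V_\R$ are non-zero and stable under $I$, so each has real dimension two, and together they span $V_\R$. Let $A_0$ be a simple factor of Picard number one. Since $\End(A_0)\otimes\R$ is a division algebra, the rank of an idempotent on the real homology of the $A_0$-isotypic component is divisible by $2\dim A_0$. One of our idempotents is non-zero on this component, so $\dim A_0=1$. Thus $A$ has no exceptional factor.
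\end{proof}

\begin{proof}[End of proof of Theorem~\ref{thmB}]
If the set is infinite for every $\varepsilon>0$, then the curve $P(S)$ is small. Theorem~\ref{thmC}(1) gives $g-\sum_j(\dim A_j-1)\leq1$. In this expression each exceptional factor contributes $1$, and every other simple factor contributes its dimension. So $A$ is either an elliptic scheme or exceptional. In both cases it has Picard number one, contrary to the hypothesis.
\end{proof}

\end{document}
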